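# Quantitative propagation of chaos for the Boltzmann equation with soft and very soft potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Kac's particle system converges at an algebraic rate to the homogeneous Boltzmann equation without cutoff, for every soft inverse power law $\gamma\in(-3,0)$. A rate was previously known only for $\gamma>-1$. In squared Wasserstein distance, our rate is $N^{-1/2+o(1)}$ for $\gamma\ge-2$, where the exponent is optimal. It is better than $N^{-1/5}$ in the whole range. The proof uses the Cortez–Fontbona coupling with dependent nonlinear processes, a sharp decoupling inequality, and a pathwise bound on clustering. It does not use Fisher information.

## 1. Introduction

### Setting

For $z\in\mathbb R^3$, $\theta\in[0,\pi/2]$ and a unit vector $n\perp z$, let
$$\mathbf c(z,\theta,n)=-\sin^2(\theta/2)\,z+\tfrac12\sin\theta\,|z|\,n .$$
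A collision replaces $v,v_*$ by $v'=v+\mathbf c$ and $v_*'=v_*-\mathbf c$, where $z=v-v_*$. We write $\mathrm{Av}$ for the uniform average over $n$, and
$$\Delta\psi=\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*).$$

A *weak solution* of the Boltzmann equation is a weakly continuous family of probability measures, with bounded second moments, such that for all $\psi\in C_b^2$,
$$\frac{d}{dt}\int\psi\,df_t=\frac12\iint|v-v_*|^\gamma\int_0^{\pi/2}\mathrm{Av}[\Delta\psi]\,\beta(\theta)\,d\theta\;f_t(dv)f_t(dv_*). \tag{1}$$
The *Kac process* $\mathbf V_t=(V_t^1,\dots,V_t^N)$ has generator
$$\Psi\mapsto\frac1N\sum_{i<j}|v_i-v_j|^\gamma\int_0^{\pi/2}\mathrm{Av}\big[\Psi(\mathbf v^{ij})-\Psi(\mathbf v)\big]\beta(\theta)\,d\theta, \tag{2}$$
where $\mathbf v^{ij}$ is the result of colliding $v_i$ and $v_j$. Section 8 shows that this process is well defined. Let $\mu^N_t=\frac1N\sum_i\delta_{V^i_t}$.

We assume
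$$\gamma\in(-3,0),\quad \nu\in(0,2),\quad c_0\theta^{-1-\nu}\le\beta(\theta)\le c_1\theta^{-1-\nu},\quad \nu>2a, \tag{H}$$
where $c_0>0$ and $a:=\max(0,-2-\gamma)$.

The last condition is automatic for $\gamma\ge-2$. Inverse power laws have $\gamma=1-2\nu$, so **every soft inverse power law satisfies (H)**. The restriction $\theta\le\pi/2$ is the usual symmetrization, which does not change the law of $\mu^N$.

### The result

**Theorem 1.** Assume (H). Let $f_0$ be a bounded probability density with finite moments of all orders. Let $f$ be a weak solution of (1) starting from $f_0$, with $f\in L^1(0,T;L^q)$ for some $q>3/(3+\gamma)$. Start the Kac process from $f_0^{\otimes N}$, and put
$$\kappa_*=\min\Big\{\frac12,\ \frac{(3-a)\,\nu}{5(\nu+2a)}\Big\}.$$
Then for every $\kappa<\kappa_*$ there is a constant $C$ such that, for all $N\ge2$,
$$\sup_{t\le T}\ \mathbb E\,W_2^2(\mu^N_t,f_t)\le CN^{-\kappa}.$$
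In particular, $\kappa_*=1/2$ if $\gamma\ge-2$, and $\kappa_*>1/5$ in all cases.

The assumption on $f$ is the known uniqueness class. Fournier and Guérin [FGu] proved that there is at most one such solution, and that one exists for small $T$. For rapidly decaying $f_0$, Imbert, Silvestre and Villani [ISV] proved existence for all $T$ under a condition on the kernel. That condition always holds for $\gamma\ge-2$, and they checked it numerically for the remaining inverse power laws.

The exponent $1/2$ cannot be improved. If $f_0$ puts mass $1/2$ on each of two separated balls, binomial fluctuations give $\mathbb EW_2^2(\mu_0^N,f_0)\ge cN^{-1/2}$.

### Previous results

For Maxwell molecules ($\gamma=0$), Mischler and Mouhot [MM] proved quantitative propagation of chaos. Cortez and Fontbona [CF] then obtained the rate $N^{-1/3}$ for $\mathbb EW_2^2$.

For soft potentials, the best previous results are the following.

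| Range | Previous result | Theorem 1 |
|---|---|---|
| $-1<\gamma<0$ | $N^{-1/3}+N^{-\ell}$, Liu–Xu–Zhang [LXZ] | $N^{-1/2+o(1)}$ |
| $-2<\gamma\le-1$ | convergence without a rate, Fournier–Mischler [FM] | $N^{-1/2+o(1)}$ |
| $-3<\gamma\le-2$ | convergence without a rate, Tabary [T] | $N^{-\kappa_*+o(1)}$ |

In [LXZ], $\ell$ tends to $2(1+\gamma)/(5+2\gamma)$ as the number of moments grows, so the rate degenerates at $\gamma=-1$. The authors explain that their method stops there, because it cannot control the singular factor $|V^i-V^j|^\gamma$ along the particle system.

All three works rely on the monotonicity of Fisher information. Our hypotheses on $f_0$ require no differentiability, but they are not implied by finite Fisher information. For the Landau–Coulomb equation, Feng and Wang [FW] recently obtained rates by a relative entropy method.

Theorem 1 concerns finite time intervals. We do not claim that $\kappa_*$ is optimal when it is less than $1/2$.

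### Method

The key idea of [CF] is to couple the particles, through optimal transport, with $N$ copies of the nonlinear process. These copies share jump times, so they are dependent and must be decoupled afterwards. We add three ingredients.

1. Because at most two copies jump at once, they concentrate as well as independent samples, up to a factor 2 (Section 3).
2. The mollified empirical measure of the Kac process satisfies a pathwise $L^p$ estimate (Section 5). This controls the singular factor down to distances of about $N^{-1/5}$.
3. Reversibility shows that collisions at smaller distances move most particles very little (Section 6).

## 2. Truncation and collision geometry

For $r,\eta\in(0,1]$, put
$$\Phi_r(z)=\max(|z|,r)^\gamma,\qquad \beta_\eta=\min(\beta,\eta^{-3}).$$
For bounded radial $\Phi\ge0$, let $\mathcal L_\Phi$ be the generator (2) with $\Phi,\beta_\eta$ in place of $|z|^\gamma,\beta$. Let $Q_\Phi(\mathbf v,d\mathbf v')$ be its jump kernel.

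Until Section 8, $\mathbf V$ denotes the process with generator $\mathcal L_{\Phi_\eta}$, and $f^\eta$ solves the correspondingly truncated equation (1). Both have bounded jump rates. **Constants never depend on $N$ or $\eta$.**

Let $B$ be the closed ball with diameter $[v,v_*]$. We have $\mathrm{Av}\,\mathbf c=-\sin^2(\theta/2)z$ and $|\mathbf c|=\sin(\theta/2)|z|$. Taylor's formula therefore gives
$$|\Delta\psi|\le C\theta|z|^2\sup_B|D^2\psi|,\qquad |\mathrm{Av}\,\Delta\psi|\le C\theta^2|z|^2\sup_B|D^2\psi|. \tag{3}$$

Fix $v_*$ and $\theta$. Put $x'=x+\mathbf c(x-v_*,\theta,n)$, $Pk(x)=\mathrm{Av}\,k(x')$ and $\lambda=\cos(\theta/2)$. With the origin at $v_*$,
$$Pk(x)=(\Theta k)(\lambda x),$$
where $\Theta$ averages over the points of equal modulus at angle $\theta/2$. The operator $\Theta$ is Markov and self-adjoint on each sphere. Hence, for radial nonincreasing $\Phi\ge0$,
$$P^*k=\lambda^{-3}(\Theta k)(\cdot/\lambda),\qquad P^*\Phi\le\lambda^{-3}\Phi\le(1+C\theta^2)\Phi. \tag{4}$$

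Let $\rho$ be radial and $\rho_r=r^{-3}\rho(\cdot/r)$. Applying $\Theta$ to $\rho(x-y)$ in $x$ or in $y$ gives the same result, by the reflection that exchanges the directions of $x$ and $y$. So $\Theta$ commutes with radial convolutions, and
$$P(\rho_r*k)=\rho_{r/\lambda}*Pk. \tag{5}$$

We next recall the coupling of collisions due to Tanaka [Ta] and Fournier–Guérin [FGu]. Let $G$ be the inverse of $H(\theta)=\int_\theta^{\pi/2}\beta_\eta$, extended by zero. The map $s\mapsto G(s/\Phi_r(z))$ sends Lebesgue measure to $\Phi_r(z)\beta_\eta(\theta)d\theta$ on $\{\theta>0\}$.

Given $z,\tilde z$, let $O$ be a rotation of minimal angle taking the direction of $z$ to that of $\tilde z$. A zero vector is assigned a fixed direction. Put
$$\mathbf c=\mathbf c\big(z,G(s/\Phi_r(z)),n\big),\qquad \tilde{\mathbf c}=\mathbf c\big(\tilde z,G(s/\Phi_r(\tilde z)),On\big). \tag{6}$$

**Lemma 2.** With $\Sigma=\Phi_r(z)+\Phi_r(\tilde z)$, and uniformly in $r$,
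$$\Big|\int_0^\infty\mathrm{Av}(\mathbf c-\tilde{\mathbf c})\,ds\Big|\le C\Sigma|z-\tilde z|,\qquad \int_0^\infty\mathrm{Av}|\mathbf c-\tilde{\mathbf c}|^2ds\le C\Sigma|z-\tilde z|^2.$$

*Proof.* For $x\in\{\frac12,1\}$, the mean value theorem gives
$$\min(|z|,|\tilde z|)\,|\Phi_r(z)^x-\Phi_r(\tilde z)^x|\le3\Sigma^x|z-\tilde z|.$$
The first integral is a bounded multiple of $\Phi_r(z)z-\Phi_r(\tilde z)\tilde z$, so the first bound follows.

Call the two angles $\theta,\tilde\theta$. Since $n\cdot On$ is at least the cosine of the rotation angle, we have $\big||z|n-|\tilde z|On\big|\le|z-\tilde z|$. Thus
$$|\mathbf c-\tilde{\mathbf c}|\le C(\theta+\tilde\theta)|z-\tilde z|+C\min(|z|,|\tilde z|)\,|\theta-\tilde\theta|.$$
Clearly $\int(\theta^2+\tilde\theta^2)ds\le C\Sigma$. Moreover,
$$\int s^2G'(s)^2ds=\int \frac{H^2}{\beta_\eta}\,d\theta\le C\int_0^{\pi/2}\max\big(\theta,\eta^{3/(1+\nu)}\big)^{1-\nu}d\theta\le C.$$
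Hence $\|\partial_yG(\cdot/y)\|_{L^2(ds)}\le Cy^{-1/2}$, which gives
$$\|\theta-\tilde\theta\|_{L^2(ds)}\le C\,|\Phi_r(z)^{1/2}-\Phi_r(\tilde z)^{1/2}|.$$
The second bound follows. ∎

Put $\omega_k(v)=(1+|v|^2)^k$.

**Lemma 3.** For small $\eta$, the norm $\|f_t^\eta\|_\infty$ and each moment of $f^\eta_t$ are bounded uniformly in $\eta$ and $t\le T$. Also $W_2(f_t^\eta,f_t)\to0$ as $\eta\to0$.

*Proof.* Let $\mathcal J(g)=\||\cdot|^\gamma*g\|_\infty$. With $\Phi=\Phi_\eta(\cdot-v_*)$, the density $f^\eta$ solves the linear equation
$$\partial_tg=\iint[P^*(\Phi g)-\Phi g]\,\beta_\eta\,d\theta\,f_t^\eta(dv_*).$$
This equation preserves order. By (4), the function $\|f_0\|_\infty\exp(C\int_0^t\mathcal J(f_s^\eta)ds)$ is a supersolution, so it bounds $f_t^\eta$. By (3),
$$\frac d{dt}\int\omega_kf^\eta_t\le C_k\,\mathcal J(f_t^\eta)\int\omega_kf_t^\eta .$$

By Hölder's inequality, $\Lambda=1+\int_0^T\mathcal J(f_t)dt$ is finite. Let $T_\eta$ be the largest $t\le T$ with $\int_0^t\mathcal J(f_s^\eta)ds\le\Lambda$. The claimed bounds hold on $[0,T_\eta]$. By (3), they also give equicontinuity in time against $C_b^2$ test functions.

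So any sequence $\eta\to0$ has a subsequence along which $T_\eta\to T_*$ and $f^\eta_{t\wedge T_\eta}$ converges in $W_2$, uniformly in $t$. The integrand in (1) converges locally uniformly off the diagonal and is dominated by $C|z|^{\gamma+2}$. The limit is therefore a bounded weak solution on $[0,T_*]$, and it equals $f$ there by [FGu].

Comparing $|z|^\gamma$ with the Lipschitz function $\Phi_r$ gives
$$|\mathcal J(g)-\mathcal J(\tilde g)|\le Cr^{3+\gamma}(\|g\|_\infty+\|\tilde g\|_\infty)+3r^{-4}W_2(g,\tilde g).$$
Consequently $\int_0^{T_\eta}\mathcal J(f^\eta)\to\int_0^{T_*}\mathcal J(f)\le\Lambda-1$. This forces $T_\eta=T$ for small $\eta$. ∎

## 3. Sharp decoupling

The next inequality has the same form as those of Finner [F] and Carlen–Lieb–Loss [CLL].

**Lemma 4.** Let $k_t(x,dy)$ be a jump kernel with bounded total mass. Let $g_t$ be the marginals of the associated Markov process started from $g_0$. Let $U^1,\dots,U^N$ be pure jump processes, adapted to a common filtration, such that:

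- the $U_0^i$ are independent with law $g_0$;
- in that filtration, $U^i$ has jump intensity $k_t(U^i_{t-},dy)$;
- at most two of the processes jump at any one time.

Then, for bounded measurable $\psi$,
$$\mathbb E\exp\sum_i\psi(U_t^i)\le\Big(\int e^{2\psi}dg_t\Big)^{N/2}. \tag{7}$$

*Proof.* Let $S_{s,t}$ be the transition operators of $k$. The processes $M^i_s=(S_{s,t}e^{2\psi})(U_s^i)$, $s\le t$, are martingales of finite variation, bounded above and away from zero. Put $Z=\prod_i(M^i)^{1/2}$. Then
$$dZ_s\le\tfrac12Z_{s-}\sum_i\frac{dM_s^i}{M^i_{s-}}.$$
Between jumps this is an equality. At a jump at most two factors change, and the inequality reads $\sqrt{xy}-1\le\frac12(x-1)+\frac12(y-1)$. Hence $\mathbb EZ_t\le\mathbb EZ_0\le(\mathbb EM_0^1)^{N/2}$. ∎

**Corollary 5.** Let $\mu_t^U=\frac1N\sum_i\delta_{U_t^i}$.

(a) If $g_t$ has a bounded moment of some order greater than 4, then $\mathbb EW_2^2(\mu_t^U,g_t)\le CN^{-1/2}$.

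(b) If $g_t$ is bounded, $\varepsilon\le1$ and $N\varepsilon^3\ge1$, then
$$\mathbb P\big(\|\Phi_\varepsilon*\mu_t^U\|_\infty>C_0\big)\le CNe^{-N\varepsilon^3},$$
where $C_0$ depends only on $\gamma$ and the bound on $g_t$.

*Proof.* Expanding (7) to second order at $\psi=0$ gives $\mathrm{Var}\,\mu_t^U(A)\le2g_t(A)/N$ for every Borel set $A$. We use the following bound from [FGl, Lemmas 5 and 6]:
$$W_2^2(\mu,g)\le C\sum_{m,l\ge0}4^{m-l}\sum_{A\in\mathcal P_{m,l}}|\mu(A)-g(A)|.$$
Here $\mathcal P_{m,l}$ is a fixed partition of the $m$-th dyadic shell $B_m$ into at most $8^l$ sets. By Cauchy–Schwarz, the inner sum has expectation at most $(2\cdot8^lg_t(B_m)/N)^{1/2}$. Summing proves (a).

For (b), tile space by cubes $A$ of side $\varepsilon$. By (7),
$$\mathbb Ee^{N\mu_t^U(A)}-1\le4Ng_t(A)\,e^{4N\varepsilon^3\|g_t\|_\infty}.$$
Apply Markov's inequality and sum over the cubes. Outside an event of probability $CNe^{-N\varepsilon^3}$, every cube has mass at most $(4\|g_t\|_\infty+1)\varepsilon^3$. Since $\gamma>-3$, this bounds $\Phi_\varepsilon*\mu_t^U$. ∎

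Part (a) also applies to the processes constructed in [CF]. It improves $N^{-1/3}$ to $N^{-1/2}$ in their Theorem 1, which answers a question raised there.

## 4. Consequences of reversibility

Each $Q_\Phi$ is reversible for the standard Gaussian measure $\mathfrak m$ on $\mathbb R^{3N}$. Put
$$\mathcal E(F)=\frac12\iint\big(F(\mathbf v')-F(\mathbf v)\big)^2\,Q_{\Phi_\eta}(\mathbf v,d\mathbf v')\,\mathfrak m(d\mathbf v).$$
Let $\mathbb P_{\rm eq}$ be the law of the process started from $\mathfrak m$. We compare $\mathbb P$ with $\mathbb P_{\rm eq}$, as in the theory of hydrodynamic limits [KL].

We have $d\mathbb P/d\mathbb P_{\rm eq}\le\exp(CN+\frac12|\mathbf V_0|^2)$. The entropy inequality, and Chebyshev's inequality for $|\mathbf V_0|^2$, give
$$\mathbb EZ\le CN+\log\mathbb E_{\rm eq}e^Z\quad(Z\ge0),\qquad \mathbb P(A)\le \frac CN+e^{CN}\mathbb P_{\rm eq}(A). \tag{8}$$

For bounded $W$, the Feynman–Kac formula and the spectral theorem show that
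$$\text{if }\int WF^2d\mathfrak m\le\mathcal E(F)\text{ for all }F,\quad\text{then }\ \mathbb E_{\rm eq}\exp\int_s^tW(\mathbf V_r)\,dr\le1. \tag{9}$$

Let $0\le\Phi\le\Phi_\eta$. Let $\alpha(\mathbf v,\mathbf v')$ be antisymmetric and bounded on the jumps of $Q_\Phi$. Put $\bar\alpha=\int\alpha\,dQ_\Phi$ and $\Gamma=\int\alpha^2dQ_\Phi$. By symmetrization and Young's inequality,
$$\int\bar\alpha F^2d\mathfrak m=\frac12\iint\alpha\,\big(F(\mathbf v)^2-F(\mathbf v')^2\big)\,dQ_\Phi\,d\mathfrak m\le\mathcal E(F)+\frac12\int\Gamma F^2d\mathfrak m .$$
Therefore
$$\mathbb E_{\rm eq}\exp\int_s^t\big(\bar\alpha-\tfrac12\Gamma\big)(\mathbf V_r)\,dr\le1. \tag{10}$$

The next lemma lets us estimate the most singular collisions through squared increments. It is a pathwise version of the device behind Villani's H-solutions [V].

**Lemma 6.** Split $\Phi_\eta=\Phi^{(1)}+\Phi^{(2)}$ into nonnegative radial parts. Let $\Psi\ge1$ be such that $\alpha=\log\Psi(\mathbf v')-\log\Psi(\mathbf v)$ is bounded on collisions. Suppose that $\Gamma=\int\alpha^2dQ_{\Phi^{(2)}}\le N^2$ everywhere. Then, with probability at least $1-C/N$, for all $t\le T$,
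$$\Psi(\mathbf V_t)\le CN\,\Psi(\mathbf V_0)\exp\int_0^t\Big(\frac{\mathcal L_{\Phi^{(1)}}\Psi}{\Psi}+2N\Gamma\Big)(\mathbf V_s)\,ds.$$

*Proof.* Let $A^{(1)}_t$ and $A_t^{(2)}$ be the sums of $\alpha$ over the jumps of each type. The process $\exp(A_t^{(1)}-\int_0^t\mathcal L_{\Phi^{(1)}}\Psi/\Psi)$ is a positive martingale of mean one. So it stays below $N$ with probability at least $1-1/N$.

Write $A^{(2)}=M+K$, where $K_t=\int_0^t\bar\alpha$ and $M$ is a martingale with $\langle M\rangle_t=\int_0^t\Gamma$. Apply Doob's inequality on each range $2^k\le1+N\langle M\rangle_t<2^{k+1}$. This gives
$$\mathbb P\big(\exists t:\ M_t>1+N\langle M\rangle_t\big)\le\sum_{k\ge0}\frac{2^{k+1}}{N4^k}=\frac4N.$$

It remains to bound $K$. Take a time grid of mesh $N^{-3}$. At each grid point $t$, (10) applied to $N\alpha$ gives
$$\mathbb P_{\rm eq}\Big(K_t>x+\frac N2\int_0^t\Gamma\Big)\le e^{-Nx}.$$
Applied to all real multiples of $\alpha$, (10) also shows that $K_t-K_s$ is sub-Gaussian with variance parameter $N^2|t-s|$. By dyadic chaining, the oscillation of $K$ on a grid interval exceeds $x$ with $\mathbb P_{\rm eq}$-probability at most $Ce^{-cNx^2}$. Take $x$ to be a large constant, sum over the grid, and use (8). ∎

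## 5. The particles do not cluster

Fix a small $\delta>0$ and an integer $p\ge3/\delta$. Set
$$R=N^\delta,\qquad \varepsilon=(R^2/N)^{1/5},\qquad b=\frac 8{3+\gamma}.$$
We take $\delta$ so small that $\varepsilon R^{4+b}\to0$ and $\varepsilon^{\nu-2a}R^{15}\to0$. We then take $N$ large, and $\eta$ small in terms of $N$. Constants may depend on $\delta$ and $p$.

Let $\rho$ be a smooth radial probability density, supported in the unit ball and positive on $\{|x|\le\frac12\}$. As in [FH], we mollify the empirical measure $\mu$ of a configuration $\mathbf v$. Put
$$u=\rho_\varepsilon*\mu,\qquad \bar u(x)=\varepsilon^{-3}\mu(B(x,4\varepsilon)),\qquad Y=\int u^p,\qquad J=\|\Phi_\varepsilon*\mu\|_\infty .$$
The function $\bar u$ is bounded by a constant times the sum of a fixed number of translates of $u$. Also $u(x)\le C\bar u(y)$ for $|x-y|\le3\varepsilon$. So, for $r\ge1$,
$$\|\bar u\|_r\le C\|u\|_r,\qquad\|u\|_\infty\le C\varepsilon^{-3/r}\|u\|_r. \tag{11}$$

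Define the good set
$$\mathcal G=\{\mathbf v:\ \max_i|v_i|\le R,\ \|u\|_p\le R\}.$$
On $\mathcal G$, (11) gives
$$\|u\|_\infty\le CR^2,\qquad\mu(B(x,r))\le CR^2r^3\quad(r\ge\varepsilon). \tag{12}$$
Hence $J\le CR^2r^{3+\gamma}+\|\Phi_r*\mu\|_\infty$ for $\varepsilon\le r\le1$. Take $r=1$, and then $r=R^{-b/4}$. By Lemma 3 and $\mathrm{Lip}(\Phi_r)\le3r^{-4}$, we obtain on $\mathcal G$
$$J\le CR^2,\qquad J\le C_1+3R^b\,W_2(\mu,f_t^\eta)\quad(t\le T). \tag{13}$$

Write $J_t=J(\mathbf V_t)$, and let
$$\tau=\inf\Big\{t:\ \mathbf V_t\notin\mathcal G\ \text{ or }\ \int_0^tJ_s\,ds\ge C_1T+1\Big\}.$$

**Proposition 7.** $\mathbb P(\tau\le T,\ \mathbf V_\tau\notin\mathcal G)\le C/N$.

The proof occupies the rest of this section. Put
$$g=u^{p/2},\qquad h=u^{p-1},\qquad k=1+u^{p-2},\qquad\psi=\rho_\varepsilon*h.$$
A collision changes $u$ by a function $\Delta u$ with $|\Delta u|\le C/(N\varepsilon^3)\le1$. By Taylor's formula, $\mathcal L_\Phi Y\le\mathrm{Lin}(\Phi)+\mathrm{Rem}(\Phi)$, where
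$$\mathrm{Lin}(\Phi)=\frac p2\iiint\Phi(z)\,\mathrm{Av}[\Delta\psi]\,\beta_\eta d\theta\,\mu(dv)\mu(dv_*),$$
$$\mathrm{Rem}(\Phi)=CN\iiint\Phi(z)\,\mathrm{Av}\Big[\int k|\Delta u|^2dx\Big]\beta_\eta d\theta\,\mu(dv)\mu(dv_*).$$
Using the unitary Fourier transform, define also
$$S=\int(1+|\xi|^\nu)|\hat g|^2d\xi,\qquad \mathcal D=\iiint\Phi_\varepsilon(x-v_*)\,\mathrm{Av}\big[(g(x')-g(x))^2\big]dx\,\beta_\eta d\theta\,\mu(dv_*).$$

**Lemma 8.** On $\mathcal G$, $\ \mathcal L_{\Phi_\varepsilon}Y\le CJ(1+Y)-c\mathcal D$.

*Proof.* Fix $\theta$ and $v_*$, and put the origin at $v_*$. Write $\Phi=\Phi_\varepsilon$ and $\mathcal M=\int\Phi\bar u^p$. A prime on a function denotes its value at $x'$. For every $r\ge1$, the operators $P$, $\Theta$ and the dilations by factors in $[\frac12,2]$ are bounded on $L^r(\Phi\,dx)$. We use this with Hölder's inequality throughout.

By symmetry, $\mathrm{Lin}(\Phi)$ is the integral against $p\,\beta_\eta d\theta\,\mu(dv_*)$ of
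$$I=\int\Phi\,(P\psi-\psi)\,d\mu .$$
By (5),
$$I=\int Ph\;\big(\rho_{\varepsilon/\lambda}*(\Phi\mu)\big)-\int h\;\big(\rho_\varepsilon*(\Phi\mu)\big).$$

Write $\rho_\varepsilon*(\Phi\mu)=\Phi u+e$. For $|x-v|\le4\varepsilon$, the values $\Phi(v)$ and $\Phi(x)$ are comparable, and they differ by at most $C\varepsilon\Phi(x)/\max(|x|,\varepsilon)$. Therefore
$$|e|+|x||\nabla e|\le C\Phi\bar u,\qquad |(\rho_{\varepsilon/\lambda}-\rho_\varepsilon)*(\Phi\mu)|\le C\theta^2\Phi\bar u. \tag{14}$$
It follows that
$$I\le\int(Ph-h)\Phi u+\int(Ph-h)e+C\theta^2\mathcal M.$$

*The main term.* For $x,y\ge0$, Young's inequality with remainder reads
$$x(y^{p-1}-x^{p-1})\le\tfrac{p-1}p(y^p-x^p)-c_p(x+y)^{p-2}(x-y)^2 .$$
With (4), it gives
$$\int(Ph-h)\Phi u\le C\theta^2\mathcal M-c_p\mathcal N,\qquad\mathcal N:=\int\Phi\,\mathrm{Av}\big[(u+u')^{p-2}(u'-u)^2\big].$$

*The commutator.* Expanding the product and using $P^*1=\lambda^{-3}$, we find
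$$2\int(Ph-h)e=-\int\mathrm{Av}[(h'-h)(e'-e)]+(\lambda^{-3}-1)\int he-\int h\,(P-P^*)e .$$
Here $(P-P^*)e=\Theta[e(\lambda\,\cdot)-\lambda^{-3}e(\cdot/\lambda)]$. By (14), the bracket is bounded in absolute value by
$$C\Phi(x)\Big(\theta^2\bar u(x/\lambda)+\int_\lambda^{1/\lambda}\bar u(sx)\,ds\Big).$$
So the last two terms are at most $C\theta^2\mathcal M$.

For the first term, integrate $\nabla e$ along the arc $x_s=x+\mathbf c(x,s,n)$, $0\le s\le\theta$. This arc has speed $|x|/2$, and $|x_s|\ge|x|/\sqrt2$. Thus
$$|e'-e|\le C\Phi(x)\int_0^\theta\bar u(x_s)\,ds.$$
Since $|h'-h|\le C(u+u')^{p-2}|u'-u|$, the first term is at most $C(\mathcal N\theta^2\mathcal M)^{1/2}$.

Altogether, $I\le C\theta^2\mathcal M-\frac12c_p\mathcal N$. Now $\int\mathcal M\,\mu(dv_*)\le CJY$ and $(g'-g)^2\le C(u+u')^{p-2}(u'-u)^2$. Hence
$$\mathrm{Lin}(\Phi)\le CJY-c\mathcal D.$$

*The remainder.* On $\mathcal G$ we have $|\mathbf c|\le R\theta$, so
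$$\int k|\Delta u|^2\le\frac{C\theta^2R^2}{N^2\varepsilon^5}\sum_{y\in\{v,v',v_*,v_*'\}}(\rho_{2\varepsilon}*k)(y).$$
Use symmetry, (5) and $N\varepsilon^5=R^2$. This gives
$$\mathrm{Rem}(\Phi)\le C\iiint\Phi_\varepsilon(x-v_*)\,\bar u\,(k+Pk)\,dx\,\theta^2\beta_\eta d\theta\,\mu(dv_*)\le CJ\int(\bar u+\bar u^{p-1}).$$
The right side is at most $CJ(1+Y)$. ∎

**Lemma 9.** On $\mathcal G$, $\ S\le CY+CR^{13}\mathcal D$.

*Proof.* We use the Fourier argument of [ADVW]. The integrand of $\mathcal D$ vanishes unless $|x-v_*|\le5R$, and there $\Phi_\varepsilon\ge cR^{-3}$. Moreover,
$$\int\mathrm{Av}[(g'-g)^2]\,dx=(1+\lambda^{-3})Y-2\int g\,P^*g.$$
The reflection used for (5) gives Bobylev's identity
$$\widehat{P^*g}(\xi)=\mathrm{Av}\big[e^{-i(\xi-\xi^+)\cdot v_*}\hat g(\xi^+)\big],\qquad\xi^+=\xi+\mathbf c(\xi,\theta,n).$$
Let $\hat\mu(\zeta)=\int e^{-i\zeta\cdot v}\mu(dv)$. Integrate in $v_*$, then use $2xy\le x^2+y^2$ and $\int\mathrm{Av}|\hat g(\xi^+)|^2d\xi=\lambda^{-3}Y$. We obtain
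$$\mathcal D\ge cR^{-3}\int|\hat g(\xi)|^2\int\mathrm{Av}\big[1-|\hat\mu(\xi-\xi^+)|^2\big]\beta_\eta\,d\theta\,d\xi.$$

By (12), each slab of width $cR^{-4}$ has $\mu$-mass at most $1/2$. So for $|\zeta|\le1/R$,
$$1-|\hat\mu(\zeta)|^2=\iint\big(1-\cos(\zeta\cdot(v-w))\big)\,\mu(dv)\mu(dw)\ge cR^{-8}|\zeta|^2.$$
Put $\Xi=\varepsilon^{-2/(2-\nu)}$. For $1\le|\xi|\le\Xi$, restrict the inner integral to $\frac12\le R|\xi|\theta\le1$. Since $|\xi-\xi^+|=|\xi|\sin(\theta/2)$, that integral is at least $cR^{-10}|\xi|^\nu$ when $\eta$ is small.

The frequencies $|\xi|\le1$ contribute at most $2Y$ to $S$. The frequencies $|\xi|>\Xi$ contribute at most $2\Xi^{\nu-2}\|\nabla g\|_2^2\le CY$, because $|\nabla u|\le C\bar u/\varepsilon$. ∎

*Proof of Proposition 7.*

**Step 1: velocities.** Apply Lemma 6 with $\Psi=\int\omega_l\,d\mu$ for an integer $l\ge2/\delta$, and with $\Phi^{(2)}=\Phi_\eta1_{|z|\le1}$. By conservation of energy, a collision changes $\Psi$ by a bounded factor. By (3), $\mathcal L_{\Phi^{(1)}}\Psi\le C\Psi$.

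For $|z|\le1$ the two weights are comparable, an observation used in [CCL]. So (3) gives
$$|\alpha|\le \frac{C\theta|z|^2\,\omega_l(v)^{1/2}\omega_l(v_*)^{1/2}}{N\Psi}.$$
Since $\gamma+4>0$, we get $N\Gamma\le C$. Also $\mathbb E\Psi(\mathbf V_0)\le C$. With probability at least $1-C/N$, we therefore have $\Psi(\mathbf V_t)\le CN^2$ on $[0,T]$. On that event $\max_i|V_t^i|^{2l}\le CN^3\le R^{2l}$.

**Step 2: density.** Take $\Psi=1+Y$, and split
$$\Phi_\eta=\Phi_\varepsilon+\Phi^{\rm mid}+\Phi^{\rm in}.$$
Here $\Phi^{\rm mid}$ and $\Phi^{\rm in}$ are the restrictions of $\Phi_\eta-\Phi_\varepsilon$ to $\varepsilon^2<|z|\le\varepsilon$ and to $|z|\le\varepsilon^2$. For $|z|\le\varepsilon$, (3) gives
$$|\Delta u|\le\frac{C\theta|z|^2}{N\varepsilon^5}1_{B(v,2\varepsilon)}. \tag{15}$$

*The middle part.* On $\mathcal G$, (12) and (15) yield
$$\mathrm{Rem}(\Phi^{\rm mid})\le CR^2\varepsilon^{3}\,\varepsilon^{2-a}\,N^{-1}\varepsilon^{-7}\int\bar uk\le C\Psi.$$
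Since $D^2\rho_\varepsilon$ has integral zero, for every $x\in B(v,\varepsilon)$ we have
$$\sup_{B(v,\varepsilon)}|D^2\psi|\le C\varepsilon^{-5}\int_{|y|\le3\varepsilon}|h(x+y)-h(x)|\,dy.$$
Integrate this against $\rho_\varepsilon(x-v)\,dx\,\mu(dv)$, and use
$$u(x)\,|h(x+y)-h(x)|\le C\big(g(x)+g(x+y)\big)\,|g(x+y)-g(x)|.$$
As $\|g(\cdot+y)-g\|_2^2\le C|y|^\nu S$ and $Y\le S$, we obtain
$$\int\sup_{B(v,\varepsilon)}|D^2\psi|\,\mu(dv)\le C\varepsilon^{\nu/2-2}S.$$
Now $\Phi^{\rm mid}|z|^2\le\varepsilon^{-2a}$. So (3) and (12) give
$$\mathrm{Lin}(\Phi^{\rm mid})\le CR^2\varepsilon^{1+\nu/2-2a}S\le CR^2\varepsilon^{\nu-2a}S.$$

*The inner part.* We take $\Phi^{(2)}=\Phi^{\rm in}$ in Lemma 6. By (15), such a collision changes $Y$ by at most
$$\frac{C\theta|z|^2}{N\varepsilon^5}\int_{B(v,2\varepsilon)}(1+u)^{p-1}.$$
In every configuration this is at most $C\theta|z|^2\Psi\le\Psi/2$. Thus $|\alpha|$ is at most $2/\Psi$ times the displayed quantity, and $\Gamma\le CN$ everywhere.

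On $\mathcal G$, use (12), the bound $\Phi^{\rm in}|z|^4\le\varepsilon^{4-2a}$, and $\int\bar u(1+u)^{p-1}\le C\Psi$. They give
$$N\Gamma\le CR^2\varepsilon^{3-2a}\,\frac{1+\|u\|_\infty^p}{\Psi}.$$
By (11) and Sobolev's inequality,
$$\|u\|_\infty^p\le C\varepsilon^{\nu-3}\|g\|^2_{6/(3-\nu)}\le C\varepsilon^{\nu-3}S.$$
Hence $N\Gamma\le C+CR^2\varepsilon^{\nu-2a}S/\Psi$.

*Conclusion.* Combine these bounds with Lemmas 8 and 9. On $\mathcal G$,
$$\frac{\mathcal L_{\Phi^{(1)}}\Psi}\Psi+2N\Gamma\le C(1+J)+\big(CR^{15}\varepsilon^{\nu-2a}-c\big)\frac{\mathcal D}\Psi\le C(1+J).$$
At time zero, Rosenthal's inequality and $N\varepsilon^3\ge1$ give $\mathbb Eu(x)^p\le C\rho_\varepsilon*f_0(x)$. So $\mathbb E\Psi(\mathbf V_0)\le C$.

By Lemma 6 and the definition of $\tau$, with probability at least $1-C/N$ we have $\Psi(\mathbf V_{\tau\wedge T})\le CN^2\le R^p$. With Step 1, this proves the proposition. ∎

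## 6. Close collisions move most particles very little

Let $n_r(\mathbf v)=N^{-2}\#\{(i,j):i\ne j,\ |v_i-v_j|\le r\}$.

**Lemma 10.** For $\eta\le r\le\varepsilon$,
$$\mathbb E\int_0^{\tau\wedge T}n_r(\mathbf V_t)\,dt\le CR^7\varepsilon^3(r/\varepsilon)^{\nu/2}.$$

*Proof.* By (8) and (9), it suffices to show that for every $F$,
$$\int_{\mathcal G}n_rF^2d\mathfrak m\le CR^7\varepsilon^3(r/\varepsilon)^{\nu/2}\Big(\int F^2d\mathfrak m+\frac{\mathcal E(F)}N\Big). \tag{16}$$
The idea is to break up a close pair by a collision with a third particle.

Put $\theta_0=\sqrt{r\varepsilon}$. Let $\Pi_{il}$ be the Markov kernel that collides $v_i$ with $v_l$, choosing $v_i'$ uniformly on the cap $\theta\le\theta_0$ of the collision sphere. It is reversible for $\mathfrak m$. Since $\beta_\eta\ge c\theta_0^{-1-\nu}$ on $(0,\theta_0]$, we have on $\mathcal G$
$$\frac1N\sum_{i\ne l}\Pi_{il}\le CR^3\theta_0^\nu\,Q_{\Phi_\eta}. \tag{17}$$

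On $\mathcal G$, (12) shows that for each $i$, at least $N/2$ indices $l$ satisfy $|v_i-v_l|\ge1/R$. So the left side of (16) is at most
$$\frac C{N^3}\sum_{i,j,l\text{ distinct}}\int_{\mathcal G}\int1_{|v_i-v_j|\le r}\,1_{|v_i-v_l|\ge1/R}\Big[\big(F(\mathbf v')-F(\mathbf v)\big)^2+F(\mathbf v')^2\Big]d\Pi_{il}\,d\mathfrak m .$$

For the first term, sum over $j$ using (12), and then apply (17). The result is at most $CR^5\varepsilon^3\theta_0^\nu\,\mathcal E(F)/N$.

For the second term, exchange $\mathbf v$ and $\mathbf v'$ by reversibility. For $|v_i-v_l|\ge1/R$, we must then bound
$$\sum_{j\ne i,l}\Pi_{il}\big(\mathbf v,\{\mathbf v'\in\mathcal G:|v_i'-v_j|\le r\}\big).$$
The cap has area at least $c\theta_0^2R^{-2}$, and a ball of radius $r$ meets any sphere in area at most $Cr^2$. Each summand is therefore at most $CR^2r/\varepsilon$.

A nonzero summand requires $|v_i-v_l|\le2R$, and hence $|v_j-v_i|\le2R\varepsilon$. It also requires the velocities other than $v_i,v_l$ to be those of a configuration in $\mathcal G$. By (12), there are at most $CNR^5\varepsilon^3$ nonzero summands. So the second term is at most $CR^7\varepsilon^3(r/\varepsilon)\int F^2d\mathfrak m$.

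Both $\theta_0^\nu$ and $r/\varepsilon$ are at most $(r/\varepsilon)^{\nu/2}$. This proves (16). ∎

Split the collisions into *far* ones, with factor $\Phi_\varepsilon$, and *close* ones, with factor $\Phi^{\rm cl}=\Phi_\eta-\Phi_\varepsilon$. Note that
$$\Phi^{\rm cl}(z)|z|^2\le\max(|z|,\eta)^{-a}\,1_{|z|\le\varepsilon}. \tag{18}$$
Let $D^i_t$ be the sum of the increments of $V^i$ due to close collisions up to time $t$. Let $K_t^i$ be its compensator. Let $w_t^i$ be the compensator of the sum of the squared lengths of these increments. Put
$$\sigma_0=\varepsilon^{(3-a)\nu/(\nu+2a)},\qquad\sigma=R^7\sigma_0,\qquad I_t=\{i:w_t^i\le\sigma\}.$$
The set $I_t$ decreases with time.

**Proposition 11.** For $t\le T$,
$$\mathbb E\,1_{t<\tau}\Big[\frac{|I_t^c|}N+\frac1N\sum_{i\in I_t}|D_t^i|^2\Big]\le C\sigma.$$

*Proof.* Let $\ell=\varepsilon\sigma_0^{2/\nu}$, so that $\varepsilon^3\ell^{-a}=(\ell/\varepsilon)^{\nu/2}=\sigma_0$. By (12) and (18), partners at distance more than $\ell$ contribute at most $CR^2\sigma_0\le\sigma/2$ to each $w^i_{t\wedge\tau}$.

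For the remaining partners, apply Lemma 10 at the scales $r=2^{-m}\ell\ge\eta$. Since $\nu/2>a$, their contribution to $\frac1N\sum_i\mathbb Ew^i_{t\wedge\tau}$ is at most
$$C\sum_rr^{-a}R^7\varepsilon^3(r/\varepsilon)^{\nu/2}\le CR^7\sigma_0^2.$$
Markov's inequality gives $\mathbb E|I^c_{t\wedge\tau}|\le CN\sigma_0$. Also
$$\sum_i\mathbb E|D^i_{t\wedge\tau}-K^i_{t\wedge\tau}|^2=\sum_i\mathbb Ew^i_{t\wedge\tau}\le CN\sigma. \tag{19}$$

To bound $K^i$, apply (10) to the close collisions, with $\alpha=\sum_i\xi_i\cdot(v_i'-v_i)$. Only two particles move, so $\alpha^2\le2\sum_i|\xi_i|^2|v_i'-v_i|^2$. Thus
$$\mathbb E_{\rm eq}\exp\sum_i\big(\xi_i\cdot K_t^i-|\xi_i|^2w_t^i\big)\le1.$$
As in the method of mixtures [PKL], integrate each $\xi_i$ against $(\sigma/\pi)^{3/2}e^{-\sigma|\xi_i|^2}d\xi_i$. This gives $\mathbb E_{\rm eq}e^Z\le1$, where
$$Z=\sum_i\Big[\frac{|K_t^i|^2}{4(\sigma+w_t^i)}-\frac32\log\Big(1+\frac{w_t^i}\sigma\Big)\Big].$$
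Then $\mathbb E_{\rm eq}e^{Z_+}\le2$, so (8) gives $\mathbb EZ_+\le CN$. Finally,
$$\sum_{i\in I_t}|K_t^i|^2\le8\sigma Z_++12\sum_iw_t^i.$$
Take expectations on $\{t<\tau\}$ and use (19). ∎

## 7. The coupling

### Construction

We adapt the construction of [CF]. Choose an optimal coupling of $\mu$ and $f_t^\eta$, measurably in $(t,\mathbf v)$; see [V2, Corollary 5.22]. Disintegrating it gives probability measures $\pi^1,\dots,\pi^N$ such that
$$\frac1N\sum_j\pi^j=f_t^\eta,\qquad\frac1N\sum_j\int|v_j-y|^2\pi^j(dy)=W_2^2(\mu,f_t^\eta). \tag{20}$$
We evaluate them at $\mathbf v=\mathbf V_{t-}$. Set $U_0^i=V_0^i$, and let $(\mathbf V,\mathbf U)$ jump as follows.

- **Far collisions.** Each pair $i<j$ receives marks $(s,n)$ with intensity $N^{-1}dt\,ds$, where $n$ is uniform and orthogonal to $z=V^i-V^j$. Draw $y\sim\pi^j$ and use (6) with $r=\varepsilon$ and $\tilde z=U^i-y$. Then $V^i$ jumps by $\mathbf c$ and $U^i$ by $\tilde{\mathbf c}$. Simultaneously, $(V^j,U^j)$ jumps by the same rule, using $(-z,s,-n)$ and a draw from $\pi^i$.
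- **Diagonal terms.** The same rule is applied once for each $j=i$. Here $z=0$, so only $U^i$ moves.
- **Close collisions.** The close collisions of $\mathbf V$ leave $\mathbf U$ unchanged. Separately, each $U^i$ collides with partners $y$ at rate $\Phi^{\rm cl}(U^i-y)f_t^\eta(dy)\,\beta_\eta d\theta$.

The total rate of nonzero jumps is bounded, and $\mathbf V$ is the truncated Kac process.

By (20), each $U^i$ collides with partners $y$ at rate $\Phi_\eta(U^i-y)f_t^\eta(dy)\,\beta_\eta d\theta$, with uniform azimuth. This is the jump kernel of the truncated nonlinear process, whose marginals are $f_t^\eta$. At most two of the $U^i$ jump together. So Corollary 5 applies with $g_t=f_t^\eta$.

### The estimate before $\tau$

Put $Z^i=V^i-D^i-U^i$, and
$$X_t=\frac1N\sum_{i\in I_t}|Z_t^i|^2,\qquad d_t=\frac1N\sum_{i\in I_t}|D_t^i|^2,$$
$$W_t=W_2(\mu_t^N,f_t^\eta),\qquad J_t^U=\|\Phi_\varepsilon*\mu_t^U\|_\infty.$$

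Close collisions of $\mathbf V$ do not change $Z^i$. By (18) and Lemma 3, close collisions of $U^i$ have drift at most $C\varepsilon^{2-a}$, and their squared increments accumulate at rate at most $C\varepsilon^{3-a}$. Since $a<1$ and $\varepsilon^{3-a}\le\sigma$, they contribute at most $|Z^i|^2+C\sigma$ to the drift of $|Z^i|^2$.

By Lemma 2, the far and diagonal collisions contribute at most
$$\frac CN\sum_j\int\big[\Phi_\varepsilon(V^i-V^j)+\Phi_\varepsilon(U^i-y)\big]\big(|Z^i|^2+|D^i|^2+|V^j-y|^2\big)\,\pi^j(dy).$$
Sum over $i\in I_t$, and use (20) and $\|\Phi_\varepsilon*f_t^\eta\|_\infty\le C$. Removing an index from $I_t$ only decreases $X_t$. So the drift of $X_t$ is at most
$$C(1+J_t)(X_t+d_t)+C(J_t+J_t^U)W_t^2+C\sigma. \tag{21}$$

Collect the error terms in
$$\zeta_t=\sigma+d_t+R^2\frac{|I_t^c|}N+\frac1N\sum_i|U_t^i|^21_{|U_t^i|>R}+W_2^2(\mu_t^U,f_t^\eta)+R^2\varepsilon^{-3}1_{J_t^U>C_0}.$$
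We have $\sigma_0\le R^2N^{-\kappa_*}$. Proposition 11, Corollary 5 and the moment bounds of Lemma 3 therefore give
$$\mathbb E\,1_{t<\tau}\zeta_t\le C(R^2\sigma+N^{-1/2})\le CR^{11}N^{-\kappa_*}.$$

Let $t<\tau$. Matching $V^i$ with $U^i$ gives $W_t^2\le C(X_t+\zeta_t)$. We also have $W_t^2\le CR^2$, $J_t^U\le\varepsilon^{-3}$ and $J_t\le CR^2$. So (21) is at most
$$C_2(1+J_t)X_t+CR^2\zeta_t.$$
Multiply $X_t$ by $\exp(-C_2\int_0^t(1+J_s)ds)$, stop at $\tau$, and take expectations. The exponential is bounded below on $[0,\tau\wedge T]$, and $X_0=0$. Hence $\mathbb EX_{t\wedge\tau}\le CR^{13}N^{-\kappa_*}$, and so
$$\mathbb E\,1_{t<\tau}W_t^2\le CR^{13}N^{-\kappa_*}. \tag{22}$$

### Removing the stopping time

Suppose that $\tau\le T$ and $\mathbf V_\tau\in\mathcal G$. Then $\int_0^\tau J_t\,dt=C_1T+1$, and (13) forces $3R^b\int_0^\tau W_t\,dt\ge1$. By Cauchy–Schwarz, (22) and Proposition 7,
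$$\mathbb P(\tau\le T)\le CR^{13+2b}N^{-\kappa_*}.$$

By conservation of energy,
$$W_t^2\le C+2\Big|\int|v|^2\,d(\mu_0^N-f_0)\Big|.$$
The last term has expectation $O(N^{-1/2})$. Together with (22), this proves
$$\sup_{t\le T}\mathbb E\,W_2^2(\mu_t^N,f_t^\eta)\le CN^{(13+2b)\delta-\kappa_*} \tag{23}$$
for all large $N$ and all $\eta\le\eta_0(N)$.

## 8. Removing the truncation

Fix $N$. Let $\tau_r$ be the first time at which two velocities come within distance $r$. By a Kac process we mean a process that solves the martingale problem for (2) up to each $\tau_r$. We now write $\mathbf V^\eta$ for the truncated process.

**Proposition 12.** There is a Kac process $\mathbf V$ with initial law $f_0^{\otimes N}$, and it is unique in law. It satisfies $\tau_r\to\infty$ almost surely as $r\to0$. For each $t$, $\mathbf V^\eta_t\to\mathbf V_t$ in law.

*Proof.* First consider the kernel $\Phi_r\beta$, for fixed $r>0$. Its martingale problem is well posed by Tanaka's argument, as in the appendix of [CF].

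Indeed, the drift and jump covariance are continuous and locally bounded, and the approximations with kernel $\Phi_r\beta_\eta$ conserve energy. So a solution exists by tightness. Represent any solution with Poisson measures, and couple it as in (6) to the process with kernel $\Phi_r\beta_\eta$. Let $G_0$ and $G_\eta$ be the functions $G$ for $\beta$ and $\beta_\eta$. Lemma 2, Doob's inequality and Gronwall's lemma bound the expected supremum on $[0,T]$ of the squared distance by
$$C_{N,r}\|G_0-G_\eta\|_{L^2}^2.$$
This tends to zero, because $G_\eta\uparrow G_0\in L^2$. We obtain both uniqueness and convergence.

Before $\tau_r$, the factors $|z|^\gamma$, $\Phi_r$ and $\Phi_\eta$ agree for $\eta\le r$. By localization of martingale problems, it now suffices to show that
$$\lim_{r\to0}\ \sup_\eta\ \mathbb P\big(\tau_{2r}(\mathbf V^\eta)\le T\big)=0.$$

Let $\chi$ be a $1/r$-Lipschitz function of $|v_1-v_2|$, equal to 1 below $2r$ and to 0 above $3r$. Collisions between particles 1 and 2 leave $\chi$ unchanged. By reversibility and symmetry,
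$$\mathcal E(\chi)\le Cr^{-2}\sum_{l\ge3}\int1_{|v_1-v_2|\le3r}\,|v_1-v_l|^{\gamma+2}\,d\mathfrak m\le C_Nr .$$
The maximal inequality of Kipnis and Varadhan [KV] for reversible processes states that
$$\mathbb P_{\rm eq}\Big(\sup_{t\le T}\chi(\mathbf V_t^\eta)\ge1\Big)\le C\Big(\int\chi^2d\mathfrak m+T\mathcal E(\chi)\Big)^{1/2}.$$
The right side tends to zero with $r$, uniformly in $\eta$. Sum over the pairs of particles. Since $d\mathbb P/d\mathbb P_{\rm eq}$ is a fixed integrable function of $\mathbf V_0$, the same conclusion holds under $\mathbb P$. ∎

*Proof of Theorem 1.* Choose $\delta$ as in Section 5, with also $(13+2b)\delta\le\kappa_*-\kappa$. Let $\eta\to0$ in (23), using Lemma 3, Proposition 12 and Fatou's lemma. This proves the bound for large $N$. Conservation of energy covers the finitely many remaining $N$. ∎
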